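\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\f}{\infty}

\begin{document}

\title{Points lying in infinitely many Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

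\begin{abstract}
Let $b\ge2$ be an integer, and let $Y$ be a proper closed $\times b$-invariant subset of the circle, for example a missing digit Cantor set. We study the set of $x$ such that $u_nx+t_n\in Y$ for infinitely many $n$. We show that it has packing dimension zero unless, along a subsequence, $u_n$ is a combination of boundedly many powers of $b$ with fixed coefficients. For integer sequences this condition is sharp. Taking $u_n=2^n$ and $b=3$ we prove the conjectures of Lagarias that the real and $3$-adic exceptional sets in Erd\H os's ternary digit problem have dimension zero. The same argument describes the large Fourier coefficients of every ergodic $\times b$-invariant measure $\mu$ of positive entropy. In particular, if $a$ and $b$ are multiplicatively independent, then the images of $\mu$ under $\times a^n$ converge to Lebesgue measure along the full sequence. This is the positive entropy case of a conjecture of Furstenberg. We also prove its analogue on tori.
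\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Fix an integer $b\ge2$. Let $\T=\R/\Z$ and $T_b(x)=bx$, and denote by $\Y_b$ the class of nonempty closed sets $Y\subsetneq\T$ with $T_b(Y)\subset Y$. For a real number $y$ we write $y\in Y$ if its class modulo $1$ lies in $Y$. The basic examples are the self-similar Cantor sets
\[
K_\lambda=\set{\sum_{i=1}^\f d_i\lambda^i: d_i\in\set{0,1,\ldots,m-1}}\qquad\textrm{with }\lambda=1/b\textrm{ and }2\le m<b.
\]
Jiang, Kong and Li \cite{JKL} asked how many different Cantor sets can contain a given point. They varied the ratio $\lambda$, and showed that the ratios for which $K_\lambda$ contains two prescribed points of $(0,1)$ form a set of full Hausdorff dimension. Here we fix the ratio and move the Cantor set by affine maps. The question becomes: \emph{how many points can lie in infinitely many of the resulting sets?} Given real sequences $\mathbf u=(u_n)$ and $\mathbf t=(t_n)$, we therefore ask for the size of
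\[
E(Y;\mathbf u,\mathbf t):=\set{x\in\R: u_nx+t_n\in Y\textrm{ for infinitely many }n}.
\]
The answer depends on the arithmetic of $\mathbf u$. For instance, let $K$ be the set of numbers in $[0,1]$ with ternary digits in $\set{0,1}$, and let $u_n=3^{2n+1}+1$. If the nonzero digits of $x\in K$ occupy only even positions, then $u_nx\in K$ for all $n$. So $E(K;\mathbf u,\mathbf 0)$ has positive dimension (cf.~\cite{AL}). We will show that examples of this kind are the only obstruction to dimension zero.

One source of our question is the conjecture of Erd\H os \cite{Erdos} that the ternary expansion of $2^n$ contains the digit $2$ for all $n>8$. Lagarias \cite{Lagarias} introduced the exceptional sets
\begin{align*}
\mathcal E(\R_+)&=\set{x>0:\textrm{the ternary expansion of $2^nx$ omits $2$ for infinitely many }n},\\
\mathcal E(\Z_3)&=\set{x\in\Z_3:\textrm{the $3$-adic expansion of $2^nx$ omits $2$ for infinitely many }n},
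\end{align*}
and conjectured that both have Hausdorff dimension zero. He proved $\dim_H\mathcal E(\Z_3)\le1/2$, and Abram, Bolshakov and Lagarias \cite{ABL} lowered the bound to $\log_3\frac{1+\sqrt5}{2}\approx0.438$. The intersection theorems of Shmerkin \cite{Shmerkin} and Wu \cite{Wu} do not directly apply, because all the Cantor sets involved have the same base and are rational dilates of each other. For recent work on dimension drop in such intersections see \cite{JLLW}.

A second source is the following conjecture of Furstenberg, recorded by Lyons \cite{Lyons}: if $a,b\ge2$ are multiplicatively independent and $\mu$ is a non-atomic $T_b$-invariant probability measure, then $T_a^n\mu$ converges to Lebesgue measure. Badea and Grivaux \cite{BG} showed that this is false in general. Suppose, however, that $\mu$ is ergodic and has positive entropy. The theorem of Rudolph \cite{Rudolph} and Johnson \cite{Johnson} says that such a $\mu$ is not $T_a$-invariant unless it is Lebesgue measure. Johnson and Rudolph \cite{JR} proved that $T_a^n\mu$ converges along a set of $n$ of density one, and Host \cite{Host} and Hochman and Shmerkin \cite{HS} proved pointwise equidistribution. These results all involve averaging over $n$. To our knowledge, convergence along the full sequence has remained open.

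To state our results, call a real sequence $(u_n)$ \emph{$b$-sparse} if there exist $\al_1,\ldots,\al_w\in\R$ and integers $k_{n,j}$ such that
\[
u_n=\al_1b^{k_{n,1}}+\cdots+\al_wb^{k_{n,w}}\qquad\textrm{for all }n.
\]
Call it \emph{$b$-rich} if it has no $b$-sparse subsequence. By the finiteness theorem for unit equations, $(a^n)$ is $b$-rich for every real $a>0$ with $\log a/\log b\notin\Q$ (see Lemma \ref{lem:unit}).

\begin{theorem}\label{th:sets}
Let $Y\in\Y_b$, and let $\mathbf u$ be $b$-rich. Then for every real sequence $\mathbf t$ the set $E(Y;\mathbf u,\mathbf t)$ has packing dimension zero, and hence Hausdorff dimension zero.
\end{theorem}

The finite form of this theorem (Proposition \ref{prop:cover}) also covers the $3$-adic problem, and we obtain both conjectures of Lagarias.

\begin{corollary}\label{cor:Lagarias}
The sets $\mathcal E(\R_+)$ and $\mathcal E(\Z_3)$ have Hausdorff and packing dimension zero.
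\end{corollary}

Next we turn to measures. Write $e(x)=e^{2\pi ix}$ and $\widehat\mu(u)=\int e(ux)\,d\mu(x)$. For an integer $u$ let $w_b(u)$ be the least $w\ge1$ such that, for some integer $1\le q\le w$, the number $qu$ is a sum of at most $w$ terms $\pm b^k$ with $k\ge0$.

\begin{theorem}\label{th:Fourier}
Let $\mu$ be an ergodic $T_b$-invariant probability measure of positive entropy, and let $\de>0$. Then there exists $w$ such that $w_b(u)\le w$ for every integer $u$ with $|\widehat\mu(u)|\ge\de$. In particular, there are only $O((\log N)^w)$ such integers with $|u|\le N$.
\end{theorem}

For integer sequences we obtain a complete classification. Here $u\mu$ denotes the image of $\mu$ under $x\mapsto ux$, and convergence of measures is in the weak-$*$ topology.

\begin{theorem}\label{th:equiv}
For a sequence of integers $\mathbf u=(u_n)$ the following are equivalent.
\begin{enumerate}[{\rm(i)}]
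\item $\mathbf u$ is $b$-rich.
\item $\dim_HE(Y;\mathbf u,\mathbf 0)=0$ for every $Y\in\Y_b$.
\item $u_nX\to\T$ in the Hausdorff metric for every $X\in\Y_b$ with $\dim_HX>0$.
\item $u_n\mu$ converges to Lebesgue measure for every ergodic $T_b$-invariant probability measure $\mu$ of positive entropy.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Furstenberg}
Let $a,b\ge2$ be multiplicatively independent integers. Then $T_a^n\mu$ converges to Lebesgue measure as $n\to\f$ for every ergodic $T_b$-invariant probability measure $\mu$ of positive entropy. Moreover, $T_a^nX\to\T$ in the Hausdorff metric for every $X\in\Y_b$ of positive Hausdorff dimension.
\end{corollary}

Finally, the statement about measures extends to tori. Katok and Spatzier \cite{KS} and Einsiedler and Lindenstrauss \cite{EL} proved rigidity theorems for positive entropy measures that are invariant under two commuting automorphisms. The next result assumes invariance under only one of the two maps.

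\begin{theorem}\label{th:torus}
Let $A$ and $B$ be commuting non-singular $d\times d$ integer matrices. Suppose that
\begin{enumerate}[{\rm(a)}]
\item $A$ has no eigenvalue of modulus one;
\item the characteristic polynomial of $A^n$ is irreducible over $\Q$ for every $n\ge1$;
\item $B^n\ne A^k$ for all $n\ge1$ and $k\in\Z$.
\end{enumerate}
If $\mu$ is an ergodic $A$-invariant probability measure on $\T^d$ of positive entropy, then $B^n\mu$ converges to Haar measure as $n\to\f$.
\end{theorem}

When the digits are independent, $\widehat\mu$ is an infinite product and Theorem \ref{th:Fourier} is classical; see Senge and Straus \cite{SS}, and Sidorov and Solomyak \cite{SiSo} for the analogous analysis of Pisot Bernoulli convolutions. For general $\mu$ we condition on the past digits, an idea we take from \cite{Host,Hochman}. The new ingredient is Lemma \ref{lem:mult}. It says that the conditional Fourier transform factorizes over well separated scales, with no mixing assumption at all. Under positive entropy each factor costs a definite amount, so a large frequency can involve only boundedly many scales.

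We prove this general principle in Section \ref{sec:key}. In Section \ref{sec:sets} we apply it to sets, and prove Theorem \ref{th:sets} and Corollary \ref{cor:Lagarias}. Section \ref{sec:measures} deals with invariant measures and contains the proofs of Theorems \ref{th:Fourier}, \ref{th:equiv} and \ref{th:torus} and of Corollary \ref{cor:Furstenberg}.

\section{Large values of a conditional Fourier transform}\label{sec:key}

In this section $V\ne\set0$ is a finite dimensional real normed space, and $A:V\to V$ is a linear map all of whose eigenvalues have modulus greater than one. We write functionals $u\in V^*$ on the left, so $uA^k$ is the functional $v\mapsto u(A^kv)$. For the results on the circle only the case $V=\R$, $A=b$ is needed.

Let $S$ be an invertible measure preserving transformation of a probability space $(\Omega,\PP)$. Let $\F_0$ be a sub-$\sigma$-algebra such that $\F_j:=S^{-j}\F_0$ increases with $j\in\Z$. Let $d_0:\Omega\to V$ be bounded and $\F_0$-measurable, so that $d_j:=d_0\circ S^j$ is $\F_j$-measurable. Define
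\[
\xi:=\sum_{j=1}^\f A^{-j}d_j,\qquad \phi(u):=\E\big[e(u\xi)\mid\F_0\big]\quad(u\in V^*).
\]
Thus $\xi$ is bounded, and each $\phi(u)$ is a random variable of modulus at most one. We say that $\xi$ is \emph{non-degenerate} if for every $u\ne0$ we have $|\phi(u)|<1$ almost surely. The norm of $L^p(\PP)$ is denoted by $\|\cdot\|_p$.

For $j\ge0$ we have
\begin{equation}\label{eq:split}
\xi=\sum_{l=1}^jA^{-l}d_l+A^{-j}(\xi\circ S^j),
\end{equation}
and the first term is $\F_j$-measurable. Hence
\begin{equation}\label{eq:shift}
\big|\E[e(u\xi)\mid\F_j]\big|=|\phi(uA^{-j})|\circ S^j.
\end{equation}

\subsection{Factorization over scales}
For $L\ge0$ put $\psi_L(u):=|\phi(uA^L)|\circ S^{-L}$.

\begin{lemma}\label{lem:limit}
For every $u\in V^*$ the sequence $\psi_L(u)$ converges in $L^2$, as $L\to\f$, to a random variable $\psi(u)$ with values in $[0,1]$. Moreover, $\psi(uA^k)=\psi(u)\circ S^k$ for all $k\in\Z$, and $\|\psi(u)\|_p\le\|\phi(u)\|_p$ for all $1\le p<\f$.
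\end{lemma}

\begin{proof}
Let $0\le L\le k$ and $f=e(uA^k\xi)$. By (\ref{eq:shift}),
\[
\big|\E[f\mid\F_{k-L}]\big|=\psi_L(u)\circ S^k,\qquad \big|\E[f\mid\F_0]\big|=\psi_k(u)\circ S^k.
\]
Since $\F_0\subset\F_{k-L}$, Jensen's inequality gives $\|\psi_k(u)\|_p\le\|\psi_L(u)\|_p$, and orthogonality gives
\begin{equation}\label{eq:energy}
\big\|\E[f\mid\F_{k-L}]-\E[f\mid\F_0]\big\|_2^2=\|\psi_L(u)\|_2^2-\|\psi_k(u)\|_2^2.
\end{equation}
The left side is at least $\|\psi_L(u)-\psi_k(u)\|_2^2$. As the numbers $\|\psi_L(u)\|_2$ decrease, $(\psi_L(u))$ is a Cauchy sequence in $L^2$. It takes values in $[0,1]$, so it converges in every $L^p$ with $p<\f$. The remaining claims follow from $\psi_0(u)=|\phi(u)|$ and $\psi_L(uA)=\psi_{L+1}(u)\circ S$.
\end{proof}

The function $\psi$ need not be continuous in $u$. What replaces continuity is the following product formula. Note that $\psi(v)$ need not be close to $\psi(0)=1$ when $v$ is small.

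\begin{lemma}\label{lem:mult}
For every $\al\in V^*$ we have
\[
\lim_{v\to0}\big\|\psi(\al+v)-\psi(\al)\psi(v)\big\|_2=0.
\]
\end{lemma}

\begin{proof}
Fix $v\in V^*$ and $0\le L\le k$. Put $f=e(\al A^k\xi)$ and $g=e(vA^k\xi)$. By (\ref{eq:split}) with $j=k-L$, there is an $\F_{k-L}$-measurable function $g'$ of modulus one such that
\[
|g-g'|\le\eta:=2\pi\|vA^L\|\,\|\xi\|_\f.
\]
We have
\[
\E[fg'\mid\F_0]-\E[f\mid\F_0]\,\E[g'\mid\F_0]=\E\Big[\big(\E[f\mid\F_{k-L}]-\E[f\mid\F_0]\big)g'\ \Big|\ \F_0\Big].
\]
The $L^2$ norm of the right side is bounded by means of (\ref{eq:energy}). Replacing $g'$ by $g$ in both terms on the left, we obtain
\[
\big\|\phi((\al+v)A^k)-\phi(\al A^k)\phi(vA^k)\big\|_2\le\big(\|\psi_L(\al)\|_2^2-\|\psi_k(\al)\|_2^2\big)^{1/2}+2\eta.
\]
Now take absolute values of the two terms on the left, compose with $S^{-k}$, and let $k\to\f$. This gives
\[
\big\|\psi(\al+v)-\psi(\al)\psi(v)\big\|_2\le\big(\|\psi_L(\al)\|_2^2-\|\psi(\al)\|_2^2\big)^{1/2}+4\pi\|vA^L\|\,\|\xi\|_\f.
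\]
The first term does not depend on $v$ and tends to zero as $L\to\f$. For fixed $L$ the second term tends to zero with $v$.
\end{proof}

Let $D:=\set{u\in V^*: 1\le\|u\|\le\|A\|}$. This is a compact set not containing $0$. Every $u\ne0$ can be written as $u'A^k$ with $u'\in D$ and $k\in\Z$: indeed, $uA^j\in D$ for the least $j\in\Z$ with $\|uA^j\|\ge1$.

\begin{lemma}\label{lem:product}
Suppose that $\xi$ is non-degenerate. Then for every $\ep>0$ there exists $w\ge1$ such that
\[
\|\psi(v_1)\cdots\psi(v_w)\|_2\le\ep\qquad\textrm{for all }v_1,\ldots,v_w\in V^*\setminus\set0.
\]
\end{lemma}

\begin{proof}
The functions $u\mapsto\E|\phi(u)|^{2w}$ are continuous on $D$, because $\xi$ is bounded. By non-degeneracy they decrease pointwise to zero as $w\to\f$. By Dini's theorem there is $w$ such that $\E|\phi(u)|^{2w}\le\ep^2$ for all $u\in D$. Lemma \ref{lem:limit} then gives $\|\psi(v)\|_{2w}\le\ep^{1/w}$ for every $v\ne0$. Now apply H\"older's inequality.
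\end{proof}

We can now prove the result on which the paper rests.

\begin{proposition}\label{prop:key}
Suppose that $\xi$ is non-degenerate, and let $(u_n)$ be a sequence in $V^*$ with $\inf_n\|\psi(u_n)\|_2>0$. Then there exist $r\ge0$, functionals $\al_1,\ldots,\al_r\in V^*$ and integers $k_{n,j}$ such that
\[
u_n=\al_1A^{k_{n,1}}+\cdots+\al_rA^{k_{n,r}}\qquad\textrm{for infinitely many }n.
\]
\end{proposition}

\begin{proof}
Let $\de=\inf_n\|\psi(u_n)\|_2$, and suppose that the conclusion fails. We claim that for every $r\ge0$ we can write, along a subsequence,
\begin{equation}\label{eq:expansion}
u_n=\sum_{j=1}^r\al_jA^{k_{n,j}}+v_n\qquad\textrm{with }\al_1,\ldots,\al_r\in D,
\end{equation}
in such a way that
\begin{equation}\label{eq:factor}
\Big\|\psi(u_n)-\psi(v_n)\prod_{j=1}^r\psi(\al_jA^{k_{n,j}})\Big\|_2\to0.
\end{equation}
For $r=0$ take $v_n=u_n$. Suppose that the claim holds for $r$. Since the conclusion fails, $v_n\ne0$ for all large $n$. Write $v_n=v_n'A^{k_n}$ with $v_n'\in D$, and pass to a subsequence along which $v_n'\to\al\in D$. By Lemma \ref{lem:mult},
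\[
\big\|\psi(v_n')-\psi(\al)\psi(v_n'-\al)\big\|_2\to0.
\]
Composing with $S^{k_n}$ and using Lemma \ref{lem:limit}, we get
\[
\big\|\psi(v_n)-\psi(\al A^{k_n})\,\psi(v_n-\al A^{k_n})\big\|_2\to0.
\]
All values of $\psi$ lie in $[0,1]$. So (\ref{eq:expansion}) and (\ref{eq:factor}) hold for $r+1$, with $\al_{r+1}=\al$, $k_{n,r+1}=k_n$ and the new remainder $v_n-\al A^{k_n}$. This proves the claim.

Take for $r$ the number $w$ given by Lemma \ref{lem:product} with $\ep=\de/2$. Then (\ref{eq:factor}) yields $\limsup\|\psi(u_n)\|_2\le\de/2$ along the subsequence, which is a contradiction.
\end{proof}

\subsection{Non-degeneracy}
Let $\mu_\om$ be the conditional law of $\xi$ given $\F_0$. Let $N_\om\subset V^*$ be the subspace of functionals that are constant on the support of $\mu_\om$. It is the kernel of the covariance form of $\mu_\om$, so it depends $\F_0$-measurably on $\om$.

\begin{lemma}\label{lem:kernel}
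Almost surely $N_{S\om}=N_\om A^{-1}$. Moreover, for each $u\in V^*$ we have $|\phi(u)|<1$ almost surely on the set $\set{\om: u\notin N_\om}$.
\end{lemma}

\begin{proof}
Let $j\ge1$. By (\ref{eq:split}), the conditional law of $\xi$ given $\F_j$ is a translate of $A^{-j}\mu_{S^j\om}$. Since $\F_0\subset\F_j$, its support is almost surely contained in the support of $\mu_\om$. Taking $j=1$ we get $N_\om A^{-1}\subset N_{S\om}$. The dimensions of $N_\om$ and $N_{S\om}$ have the same distribution, so equality holds almost surely.

Fix $u$, and choose $j$ with $2\|uA^{-j}\|\,\|\xi\|_\f<1$. If $|\phi(u)(\om)|=1$, then $u$ maps the support of $\mu_\om$ into a coset of $\Z$. The image under $u$ of the support of the conditional law given $\F_j$ lies in this coset and has diameter less than one. So it is a single point. Hence $uA^{-j}\in N_{S^j\om}=N_\om A^{-j}$, that is, $u\in N_\om$.
\end{proof}

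\begin{lemma}\label{lem:scalar}
Let $V=\R$ and $A=b$. Suppose that $d_0$ takes values in $\set{0,1,\ldots,b-1}$, and that the conditional entropy $H(d_1\mid\F_0)$ is positive. Then there is an $S$-invariant set $\Omega_0\in\F_0$ of positive measure such that $\xi$ is non-degenerate with respect to $\PP(\,\cdot\mid\Omega_0)$.
\end{lemma}

\begin{proof}
Let $\Omega_0=\set{\om: N_\om=\set0}$. By Lemma \ref{lem:kernel} it is invariant up to a null set, and $|\phi(u)|<1$ almost surely on $\Omega_0$ for each $u\ne0$. Conditioning on $\Omega_0\in\F_0$ does not change the measures $\mu_\om$ for $\om\in\Omega_0$.

If $\PP(\Omega_0)=0$, then $\xi$ is $\F_0$-measurable. A real number has at most two expansions in base $b$, so for every $n$,
\[
nH(d_1\mid\F_0)=\sum_{j=1}^nH(d_j\mid\F_{j-1})\le H(d_1,\ldots,d_n\mid\F_0)\le\log2.
\]
This contradicts $H(d_1\mid\F_0)>0$.
\end{proof}

\section{Dimension of the exceptional sets}\label{sec:sets}

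We first prove a finite form of Theorem \ref{th:sets}, which is uniform in the translations. By an \emph{interval of level $N$} we mean an interval $[ib^{-N},(i+1)b^{-N})$ with $0\le i<b^N$. The passage from a set to a stationary process follows Furstenberg \cite{Furstenberg}.

\begin{proposition}\label{prop:cover}
Let $Y\in\Y_b$, let $(u_n)$ be $b$-rich, and let $\ep>0$. Then there exists $k$ such that for all $t_1,\ldots,t_k\in\R$ and all $N\ge k$ the set
\[
\set{x\in[0,1): u_nx+t_n\in Y\textrm{ for }1\le n\le k}
\]
meets at most $b^{\ep N}$ intervals of level $N$.
\end{proposition}

\begin{proof}
Suppose not. Then for every $k$ there are numbers $t_1^{(k)},\ldots,t_k^{(k)}$, an integer $N_k\ge k$, and a set $G_k\subset[0,1)$ of more than $b^{\ep N_k}$ points lying in distinct intervals of level $N_k$, such that $u_nx+t_n^{(k)}\in Y$ for all $x\in G_k$ and $n\le k$.

{\bf A stationary process.} Consider the compact metrizable space
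\[
\Omega=\big(\set{0,1,\ldots,b-1}\times\T^\N\big)^\Z
\]
with coordinates $d_j$ and $\tau_{j,n}$, where $j\in\Z$ and $n\in\N$. Let $S$ be the left shift, and let $\F_0$ be generated by the coordinates with $j\le0$. The function $\xi=\sum_{j\ge1}d_jb^{-j}$ is continuous on $\Omega$.

To a point $x\in G_k$ with greedy base $b$ digits $x_1,x_2,\ldots$ we attach the point $\om(x)\in\Omega$ given by
\[
d_j=x_j\quad(j\ge1),\qquad \tau_{j,n}=b^j\Big(u_n\sum_{l=1}^jx_lb^{-l}+t_n^{(k)}\Big)\bmod1\quad(j\ge0,\ n\le k),
\]
all other coordinates being zero. For $j\ge0$ and $n\le k$, the value of $\tau_{0,n}+u_n\xi$ at $S^j\om(x)$ equals $b^j(u_nx+t_n^{(k)})$ modulo $1$, and so it lies in $Y$.

Let $x$ be uniformly distributed on $G_k$, let $\PP_{k,j}$ be the law of $S^j\om(x)$, and put $\PP_k=N_k^{-1}\sum_{j=0}^{N_k-1}\PP_{k,j}$. Let $\PP$ be a weak-$*$ limit point of $(\PP_k)$. Then $\PP$ is $S$-invariant. Since $Y$ is closed,
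\begin{equation}\label{eq:confined}
\tau_{0,n}+u_n\xi\in Y\quad\textrm{for all $n$, $\PP$-almost surely.}
\end{equation}

{\bf Positive entropy.} Let $\mathcal P$ be a finite $\F_0$-measurable partition whose atoms have $\PP$-null boundaries. The atom containing $S^j\om(x)$ is determined by $x_1,\ldots,x_j$. Conditional entropy is concave in the measure, so
\[
H_{\PP_k}(d_1\mid\mathcal P)\ge\frac1{N_k}\sum_{j=0}^{N_k-1}H(x_{j+1}\mid x_1,\ldots,x_j)=\frac{\log\#G_k}{N_k}\ge\ep\log b.
\]
Passing to the limit gives $H_\PP(d_1\mid\mathcal P)\ge\ep\log b$. There is an increasing sequence of such partitions generating $\F_0$, and hence $H_\PP(d_1\mid\F_0)\ge\ep\log b$. By Lemma \ref{lem:scalar} we may condition $\PP$ on an invariant set and assume that $\xi$ is non-degenerate. Property (\ref{eq:confined}) is preserved.

{\bf Large frequencies.} Since $Y\ne\T$ is closed, there is a real continuous function on $\T$ with mean zero that is at least $2$ on $Y$. A suitable Fej\'er mean of it is a real trigonometric polynomial
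\[
p(y)=\sum_{0<|m|\le M}c_me(my)\qquad\textrm{with }p\ge1\textrm{ on }Y.
\]
By (\ref{eq:confined}) and the invariance of $Y$, we have $p(b^L(\tau_{0,n}+u_n\xi))\ge1$ almost surely for all $L\ge0$. Take conditional expectations given $\F_0$. As $\tau_{0,n}$ is $\F_0$-measurable, we obtain $1\le\sum_m|c_m|\,|\phi(mu_nb^L)|$. Taking $L^2$ norms and letting $L\to\f$ gives
\[
1\le\sum_{0<|m|\le M}|c_m|\,\|\psi(mu_n)\|_2\qquad\textrm{for all }n.
\]
So for some fixed $m\ne0$ the numbers $\|\psi(mu_n)\|_2$ are bounded away from zero along a subsequence. By Proposition \ref{prop:key} the sequence $(mu_n)$ has a $b$-sparse subsequence. Then so does $(u_n)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sets}]
Translating $x$ only changes $\mathbf t$, so it suffices to treat the part of $E(Y;\mathbf u,\mathbf t)$ in $[0,1)$. For a finite set $F\subset\N$ let
\[
E_F=\set{x\in[0,1): u_nx+t_n\in Y\textrm{ for all }n\in F}.
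\]
Fix $\ep>0$ and $x\in E(Y;\mathbf u,\mathbf t)\cap[0,1)$. The indices $n$ with $u_nx+t_n\in Y$ define a subsequence of $\mathbf u$, which is again $b$-rich. By Proposition \ref{prop:cover} there is a finite set $F$ of these indices such that $E_F$ has upper box dimension at most $\ep$, and clearly $x\in E_F$.

There are only countably many finite sets $F$. Hence $E(Y;\mathbf u,\mathbf t)\cap[0,1)$ is covered by countably many sets of upper box dimension at most $\ep$, and its packing dimension is at most $\ep$. Let $\ep\to0$.
\end{proof}

For the applications we need the following theorem (see \cite[Theorem 1.1]{ESS} for a quantitative form). If $\Gamma$ is a finitely generated subgroup of $\C^*$ and $a_1,\ldots,a_r\in\C^*$, then the equation $a_1z_1+\cdots+a_rz_r=1$ has only finitely many solutions $z_1,\ldots,z_r\in\Gamma$ for which no nonempty subsum of the left side vanishes.

\begin{lemma}\label{lem:unit}
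Let $\beta,\theta\in\C^*$ satisfy $\beta^n\ne\theta^k$ for all $n\ge1$ and $k\in\Z$, and let $\al_1,\ldots,\al_r\in\C$. Then there are only finitely many $n\in\N$ such that $\beta^n=\sum_{j=1}^r\al_j\theta^{k_j}$ for some integers $k_1,\ldots,k_r$. In particular, $(a^n)$ is $b$-rich whenever $a>0$ and $\log a/\log b\notin\Q$.
\end{lemma}

\begin{proof}
Divide the equation by $\beta^n$, and delete vanishing subsums until none is left. We get $\sum_{j\in J}\al_j\theta^{k_j}\beta^{-n}=1$ for a nonempty set $J$, with no vanishing subsum. By the theorem just quoted, the numbers $\theta^{k_j}\beta^{-n}$, $j\in J$, lie in a finite set that does not depend on the solution. By hypothesis, the value of $\theta^k\beta^{-n}$ determines $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lagarias}]
Let $K\in\Y_3$ be the set of numbers with ternary digits in $\set{0,1}$. The sequence $\mathbf u=(2^n)$ is $3$-rich by Lemma \ref{lem:unit}, and $\mathcal E(\R_+)\subset E(K;\mathbf u,\mathbf 0)$. So the real case follows from Theorem \ref{th:sets}.

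For a finite set $F\subset\N$ define
\begin{align*}
E_F&=\set{y\in[0,1): 2^ny\in K\textrm{ for all }n\in F},\\
Z_F&=\set{x\in\Z_3: 2^nx\textrm{ omits the digit $2$ for all }n\in F}.
\end{align*}
Let $x\in Z_F$, and let $r\in\set{0,\ldots,3^N-1}$ be its residue modulo $3^N$. For $n\in F$ the least non-negative residue of $2^nr$ modulo $3^N$ has ternary digits in $\set{0,1}$. Therefore $r/3^N\in E_F$. It follows that the number of residue classes modulo $3^N$ meeting $Z_F$ is at most the number of intervals of level $N$ meeting $E_F$.

Given $\ep>0$, Proposition \ref{prop:cover} now shows that each $x\in\mathcal E(\Z_3)$ lies in a set $Z_F$ of upper box dimension at most $\ep$. We conclude as in the proof of Theorem \ref{th:sets}.
\end{proof}

\begin{remark}
Let $Y\in\Y_b$, and let $G\subset\R$ have positive packing dimension. Then there are only countably many $u\in\R$ such that $uG+t\subset Y$ for some $t$. Otherwise we could choose a sequence of such $u$ that is linearly independent over $\Q$. It would be $b$-rich, since a $b$-sparse sequence spans a finite dimensional space over $\Q$, and this contradicts Theorem \ref{th:sets}.
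\end{remark}

\section{Fourier coefficients of invariant measures}\label{sec:measures}

\subsection{Measures on the circle}
We first relate sparseness to the function $w_b$.

\begin{lemma}\label{lem:integer}
If a sequence of integers $(u_n)$ is $b$-sparse, then there exist $q,w\ge1$ such that every $qu_n$ is a sum of at most $w$ terms $\pm b^k$ with $k\ge0$. In particular, $w_b(u_n)$ is bounded.
\end{lemma}

\begin{proof}
Let $u_n=\sum_j\al_jb^{k_{n,j}}$. Applying a $\Q$-linear map $\R\to\Q$ that fixes $1$, we may assume that the $\al_j$ are rational. Let $q$ be their common denominator. Then $qu_n$ is a sum of $w:=\sum_j|q\al_j|$ terms $\pm b^k$ with $k\in\Z$. The terms with $k<0$ add up to an integer whose absolute value is at most the number of these terms. So they can be replaced by at most as many terms $\pm1$.
\end{proof}

\begin{lemma}\label{lem:circle}
Let $\mu$ be an ergodic $T_b$-invariant probability measure of positive entropy. If $(u_n)$ is a sequence of integers with $\inf_n|\widehat\mu(u_n)|>0$, then it has a $b$-sparse subsequence.
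\end{lemma}

\begin{proof}
The base $b$ digits of a $\mu$-random point form a stationary ergodic process. Extend it to a two-sided process $(d_j)_{j\in\Z}$, and let $\F_0$ be generated by the $d_j$ with $j\le0$. Then $\xi=\sum_{j\ge1}d_jb^{-j}$ has law $\mu$, and $H(d_1\mid\F_0)$ is the entropy of $\mu$. By Lemma \ref{lem:scalar} and ergodicity, $\xi$ is non-degenerate.

For an integer $u$ and $L\ge0$, invariance gives
\[
|\widehat\mu(u)|=|\widehat\mu(ub^L)|=|\E\phi(ub^L)|\le\|\psi_L(u)\|_2.
\]
Hence $|\widehat\mu(u)|\le\|\psi(u)\|_2$, and Proposition \ref{prop:key} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Fourier}]
If no such $w$ existed, there would be integers $u_n$ with $|\widehat\mu(u_n)|\ge\de$ and $w_b(u_n)\to\f$. This contradicts Lemmas \ref{lem:circle} and \ref{lem:integer}.

For the count, let $J$ be the least integer with $b^J>2wN$. If $|u|\le N$ and $1\le q\le w$, then $u$ is determined by $q$ and the residue of $qu$ modulo $b^J$. Sums of at most $w$ terms $\pm b^k$ occupy at most $(2J+1)^w$ residue classes modulo $b^J$. So there are at most $w(2J+1)^w$ integers $|u|\le N$ with $w_b(u)\le w$.
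\end{proof}

\begin{proof}[Proof of Theorem \ref{th:equiv}]
(i)$\Rightarrow$(ii) is a special case of Theorem \ref{th:sets}.

(ii)$\Rightarrow$(iii). Suppose that $u_nX$ does not converge to $\T$. Then there is a nonempty open interval $I$ that is disjoint from $u_nX$ for infinitely many $n$. Each $u_nX$ is $T_b$-invariant, so for these $n$ it is contained in
\[
Y=\set{y\in\T: T_b^jy\notin I\textrm{ for all }j\ge0}\in\Y_b.
\]
Thus $X\subset E(Y;\mathbf u,\mathbf 0)$, and (ii) gives $\dim_HX=0$.

(i)$\Rightarrow$(iv). For each integer $m\ne0$ the sequence $(mu_n)$ is $b$-rich. So $\widehat\mu(mu_n)\to0$ by Lemma \ref{lem:circle}.

It remains to show that (iii) and (iv) both fail if (i) fails. Pass to a $b$-sparse subsequence, take $q$ and $w$ from Lemma \ref{lem:integer}, and put $p=w+1$. Let
\[
C=\set{\sum_{j=1}^\f\epsilon_jb^{-pj}:\epsilon_j\in\set{0,1}},\qquad X_0=\bigcup_{i=0}^{p-1}T_b^iC.
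\]
The set $X_0$ is closed, $T_b$-invariant and contains $0$. Its Hausdorff and box dimensions equal $\log2/(p\log b)\le1/p$. Let $Y$ be the set of sums of $w$ elements of $X_0\cup(-X_0)$. Its upper box dimension is at most $w/p<1$, so $Y\in\Y_b$. The set $X=qX_0\in\Y_b$ has positive dimension, and $u_nX\subset Y$ along the subsequence. So (iii) fails.

Let $\nu$ be the coin tossing measure on $C$. Then $\mu_0=p^{-1}\sum_{i=0}^{p-1}T_b^i\nu$ is $T_b$-invariant and ergodic, and has positive entropy. The same holds for its finite-to-one image $\mu=q\mu_0$. Along the subsequence $u_n\mu$ is supported on $Y$, so (iv) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Furstenberg}]
The sequence $(a^n)$ is $b$-rich by Lemma \ref{lem:unit}. Apply Theorem \ref{th:equiv}.
\end{proof}

\subsection{Measures on tori}
In higher dimensions $\xi$ may be degenerate in some directions. We show that these directions form a fixed invariant subspace, and remove it.

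\begin{proof}[Proof of Theorem \ref{th:torus}]
By (b), every power $A^n$ has $d$ distinct eigenvalues. So $A$ is semisimple, and it is a polynomial in $A^n$ for each $n\ge1$.

{\bf Digits.} Let $(\Omega,\PP,S)$ be the natural extension of $(\T^d,\mu,A)$, which is ergodic. We write its points as sequences $(y_j)_{j\in\Z}$ with $y_j\in[0,1)^d$ and $y_j\equiv Ay_{j-1}\pmod{\Z^d}$. The vectors $z_j=Ay_{j-1}-y_j\in\Z^d$ take finitely many values. Let $\F_0$ be generated by the $z_j$ with $j\le0$.

By (a) we have $\R^d=V\oplus V'$, where $V\ne\set0$ and $V'$ are the expanding and contracting subspaces of $A$. Let $\pi$ and $\pi'$ be the corresponding projections. Since the $y_j$ are bounded,
\[
\xi:=\pi y_0=\sum_{j\ge1}A^{-j}\pi z_j,\qquad \pi'y_0=-\sum_{j\le0}A^{-j}\pi'z_j.
\]
We are thus in the setting of Section \ref{sec:key} with $d_j=\pi z_j$, and $\pi'y_0$ is $\F_0$-measurable. These formulas also show that the $z_j$ generate the system. So $H(z_1\mid\F_0)$ equals the entropy of $\mu$, which is positive. As $z_1$ is a function of $y_0$, it follows that $\xi$ is not $\F_0$-measurable.

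{\bf Removing the degenerate directions.} Let $N$ be the space of $u\in V^*$ such that $u\in N_\om$ almost surely, that is, such that $u\xi$ is $\F_0$-measurable. Then $N\ne V^*$, and $NA=N$ by Lemma \ref{lem:kernel}. We claim that
\begin{equation}\label{eq:zero-one}
\PP(u\in N_\om)=0\qquad\textrm{for every }u\in V^*\setminus N.
\end{equation}
Indeed, suppose that $\PP(u\in N_\om)>0$. Choose a subspace $W\ni u$ of largest dimension such that $G=\set{\om: W\subset N_\om}$ has positive measure. By Poincar\'e recurrence, $\PP(G\cap S^{-n}G)>0$ for some $n\ge1$. On this intersection $N_\om$ contains $W+WA^n$, by Lemma \ref{lem:kernel}. Maximality gives $WA^n=W$, and hence $WA=W$. Therefore $G$ is invariant, and $\PP(G)=1$ by ergodicity. So $u\in N$, which proves (\ref{eq:zero-one}).

Let $V_0\subset V$ be the annihilator of $N$. It is nonzero and $A$-invariant. Let $\pi_0$ be the projection of $\R^d$ onto $V_0$ that commutes with $A$. The functionals on $V$ that vanish on $V_0$ are exactly those in $N$, so $y_0-\pi_0y_0$ is $\F_0$-measurable. If $u\in V_0^*$ is nonzero, then $u\pi_0|_V\notin N$. By (\ref{eq:zero-one}) and Lemma \ref{lem:kernel}, the series
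\[
\pi_0y_0=\sum_{j\ge1}A^{-j}\pi_0z_j
\]
is therefore non-degenerate. From now on $\psi_L$ and $\psi$ refer to this series in the space $V_0$.

{\bf Conclusion.} For a row vector $u\in\Z^d$ put $\widehat\mu(u)=\E\,e(uy_0)$. Since $y_0-\pi_0y_0$ is $\F_0$-measurable,
\[
|\widehat\mu(u)|=|\widehat\mu(uA^L)|\le\|\psi_L(u|_{V_0})\|_2\qquad\textrm{for all }L\ge0.
\]
Hence $|\widehat\mu(u)|\le\|\psi(u|_{V_0})\|_2$. Suppose that $\widehat\mu(uB^n)$ does not tend to zero for some $u\in\Z^d\setminus\set0$. By Proposition \ref{prop:key} there are $\al_1,\ldots,\al_r\in V_0^*$ and integers $k_{n,j}$ such that
\begin{equation}\label{eq:torus}
uB^n|_{V_0}=\sum_{j=1}^r\al_jA^{k_{n,j}}\qquad\textrm{for infinitely many }n.
\end{equation}
Let $v$ be an eigenvector of $A$ in the complexification of $V_0$, say $Av=\theta v$. Since $\theta$ is a simple eigenvalue and $B$ commutes with $A$, we have $Bv=\beta v$ for some $\beta\ne0$. The rational row vectors annihilating $v$ form a proper $A$-invariant subspace of $\Q^d$, and this subspace is zero by (b). In particular $uv\ne0$. For the same reason $\beta^n=\theta^k$ would imply $B^n=A^k$, which (c) excludes for $n\ge1$.

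Evaluating (\ref{eq:torus}) at $v$, we find that
\[
\beta^n=\sum_{j=1}^r\frac{\al_jv}{uv}\,\theta^{k_{n,j}}\qquad\textrm{for infinitely many }n.
\]
This contradicts Lemma \ref{lem:unit}. So $\widehat\mu(uB^n)\to0$ for every $u\ne0$, which means that $B^n\mu$ converges to Haar measure.
\end{proof}

\begin{remark}
Our results are qualitative. The number $w$ in Theorem \ref{th:Fourier} depends on $\mu$, and we obtain no rate in Corollary \ref{cor:Furstenberg}. We do not know whether the number $k$ in Proposition \ref{prop:cover} can be chosen uniformly over all subsequences of $(2^n)$. Corollary \ref{cor:Lagarias} says nothing about any individual point, so the conjecture of Erd\H os itself remains open.
\end{remark}

\end{document}
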